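\documentclass[12pt]{article}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conjecture}{Conjecture}
\newtheorem{question}[conjecture]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ochi}{\overline{\chi}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bt}{\mathbf{t}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rist}{rist}

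\numberwithin{equation}{section}

\begin{document}

\title{Open Subgroups of Random Pro-$p$ Groups of Positive Deficiency}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p>11000$ be a prime and let $G$ be the pro-$p$ group defined by $d$ generators and $n<d$ Haar-random relators. We prove that almost surely $d(U)=(d-n-1+o(1))[G:U]$, where $U$ runs over all open subgroups of $G$. In particular almost every pro-$p$ group of deficiency one has subexponential subgroup growth. This disproves a conjecture of Grunewald, Jaikin-Zapirain, Pinto and Zalesskii, according to which $\Z_p$ and $\Z_p\rtimes\Z_p$ are the only such groups. We deduce that in a random pro-$p$ group of positive deficiency every normal subgroup of infinite index is free. We also obtain a bound for the mod $p$ homology growth of random discrete groups which is uniform over all towers of $p$-covers.
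\\
2020. \emph{Mathematics Subject Classification}
Primary: 20E18. Secondary: 20E07, 20P05.
\end{abstract}

\tableofcontents

\section{Introduction}

If a pro-$p$ group $G$ has a presentation with $d$ generators and $n$ relators, then the number of generators of an open subgroup $U$ satisfies
\begin{equation}\label{lower}
d(U)-1\ge (d-n-1)[G:U].
\end{equation}
So in deficiency at least two $d(U)$ grows linearly with the index. In deficiency one the inequality says nothing, but there are reasons to expect linear growth here too. Lackenby \cite{La1} proved that if a discrete group of positive deficiency has subgroups of finite index with unbounded mod $2$ first Betti numbers, then these numbers exceed $m/(\sqrt{\log m}\,\log\log m)$ for infinitely many indices $m$. For odd primes he obtained a power of $m$.

Let $a_m(G)$ be the number of open subgroups of index $m$. The group $G$ has \emph{subexponential subgroup growth} if $\limsup a_m(G)^{1/m}=1$. For a finitely generated pro-$p$ group this is equivalent to $d(U)=o([G:U])$, see \cite{La2}. The groups of deficiency one are those for which
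$$\ochi_2(G,\F_p)=\dim H^1(G,\F_p)-\dim H^2(G,\F_p)-1$$
vanishes. Grunewald, Jaikin-Zapirain, Pinto and Zalesskii found that the two conditions together are very restrictive.

\begin{theorem}[{\cite[\S3.4]{GJPZ}}]\label{gjpz}
Suppose that $G$ is a finitely generated pro-$p$ group with subexponential subgroup growth and $\ochi_2(G,\F_p)=0$. Then $G$ is an extension of a finitely generated free pro-$p$ group by $\Z_p$, and every finitely generated subgroup of infinite index in $G$ is free pro-$p$.
\end{theorem}

They expected that there are only the obvious examples.

\begin{conjecture}[{\cite[Conjecture 1]{GJPZ}}]\label{conj}
The only groups satisfying the hypotheses of Theorem \ref{gjpz} are $\Z_p$ and $\Z_p\rtimes\Z_p$.
\end{conjecture}

In this paper we show, for all large primes, that
\begin{itemize}
\item for almost every presentation of positive deficiency, (\ref{lower}) is asymptotically an equality for all open subgroups at once,
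\item almost every presentation of deficiency one on at least three generators is a counterexample to Conjecture \ref{conj}.
\end{itemize}

Let $F$ be the free pro-$p$ group of rank $d$. For $\br=(r_1,\dots,r_n)\in F^n$ let $G_\br$ be the quotient of $F$ by the closed normal subgroup generated by the $r_i$. We give $F^n$ its Haar measure. Random groups of this kind have been studied in \cite{BE,LW}. Our main result is the following.

\begin{theorem}\label{main}
Let $p>11000$ be a prime and let $1\le n<d$. For almost every $\br\in F^n$ the group $G=G_\br$ satisfies
$$\lim_{[G:U]\to\infty}\frac{d(U)}{[G:U]}=d-n-1,$$
where $U$ runs over all open subgroups of $G$.
\end{theorem}

The subgroups $U$ need not be normal, and they need not shrink to the identity. This is the difference from approximation theorems such as that of Jaikin-Zapirain and Souza \cite{JS} for free-by-$\Z_p$ groups, which concern normal chains with trivial intersection. It is also what is needed to control subgroup growth.

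\begin{theorem}\label{counter}
Let $p>11000$ be a prime and let $d\ge3$. For almost every $\br\in\Phi(F)^{d-1}$ the group $G=G_\br$ has subexponential subgroup growth, $d(G)=d$ and $\ochi_2(G,\F_p)=0$. In particular Conjecture \ref{conj} is false.
\end{theorem}

Thus Theorem \ref{gjpz} describes the typical pro-$p$ group of deficiency one. The groups of Theorem \ref{counter} satisfy the Golod--Shafarevich inequality $d-1<d^2/4$, so they also answer a question of Barnea and Schlage-Puchta \cite{BS}, who asked for a generalized Golod--Shafarevich group of subexponential subgroup growth.

For normal subgroups we obtain a statement in every positive deficiency, with no assumption of finite generation.

\begin{corollary}\label{normal}
Let $p>11000$ and $1\le n<d$. For almost every $\br\in F^n$, every closed normal subgroup of infinite index in $G_\br$ is a free pro-$p$ group.
\end{corollary}

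In Section \ref{discrete} we apply Theorem \ref{main} to discrete groups. We do not know whether the theorem holds for small primes, and the proof gives neither an explicit example nor a rate of convergence. The questions on Kleinian groups raised in \cite{GJPZ} are not settled here.

Let us describe the proof. If the theorem fails for $\br$, there is an infinite chain of subgroups along which the Fox matrix of $\br$ has a cokernel of positive density. Far down the chain, a step of index $p$ must then multiply the dimension of this cokernel by almost exactly $p$. For a given chain this is improbable, but the number of chains is large. We attach to a chain of length $k$ an integer $D$, its \emph{complexity}, which governs both quantities. There are at most $p^{k^9D}$ chains of length $k$ and complexity $D$, and for each of them the probability in question is at most $p^{-ck^{10}D}$. Both estimates are proved in Section \ref{finite}; the first needs an inequality for sums of down-sets from Section \ref{downsets}. The second needs a non-degeneracy property of the Fox matrix, which is established in Section \ref{excessive}.

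Several of the tools have older sources. The coordinates of Section \ref{chains} go back to Kaloujnine \cite{Ka}. The counting argument is modelled on the order bound of Feng and Rao \cite{FR}. Proposition \ref{box} is a relative of the Freiman--Ruzsa theorem for down-sets of Green and Tao \cite{GT}. Lemma \ref{code} is a variant of a known bound for group codes, see \cite{BM}. The proof of Proposition \ref{nondeg} was suggested by the control theorems for ideals of Iwasawa algebras \cite{AWZ}.

\section{Preliminaries}

Subgroups are closed and cocycles are continuous. Dimensions and ranks are taken over $\F_p$. The following notation is fixed throughout.

\begin{itemize}
\item $p>11000$ is a prime, $J=5151$ and $h=(p+1)/2$. The essential use of the size of $p$ is the inequality $h+1+J\le p-1$.
\item $g_1,\dots,g_d$ is a basis of $F$, $R$ is the normal closure of $r_1,\dots,r_n$, and $G=F/R$.
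\item $H_V$ is the core of $H$ in $V$, and $[a,b]=aba^{-1}b^{-1}$.
\item $\Omega=\{0,1,\dots,p-1\}$, and $e_1,\dots,e_k$ is the standard basis of $\Z^k$.
\item $\le$ is the coordinatewise order on $\Z^k$, and $\prec$ is the lexicographic order in which later coordinates are more significant.
\item A \emph{down-set} is a subset of $\Omega^k$ which with $u$ contains every $u'\in\Omega^k$ such that $u'\le u$.
\end{itemize}

For a $1$-cocycle $\gamma$ of $F$ with values in a left module we have
\begin{equation}\label{comm}
\gamma([a,b])=(a-1)\gamma(b)-(b-1)\gamma(a)-([a,b]-1)\gamma(ba).
\end{equation}
If $N$ is a normal subgroup acting trivially on the module, then $\gamma|_N$ is a homomorphism, it depends only on the class of $\gamma$, and $\gamma(gqg^{-1})=g\gamma(q)$ for $q\in N$ and $g\in F$.

\subsection{Chains and coordinates}\label{chains}

For $H\le F$ let $C(H\backslash F)$ be the space of continuous functions $H\backslash F\to\F_p$. It is a left $F$-module, with $(gf)(x)=f(xg)$.

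A \emph{chain} is a finite or infinite sequence $F=V_0>V_1>\cdots$ with $[V_{a-1}:V_a]=p$. We put
$$X_a=V_a\backslash F,\qquad C_a=C(X_a),\qquad N_a=(V_a)_F,$$
so that $C_0\subset C_1\subset\cdots$ and $\dim C_a=p^a$. The chain is \emph{admissible} if $N_a\ne N_{a-1}$ for all $a\ge1$. Every subgroup $H$ of infinite index is the intersection of an admissible chain. Indeed, take a chain $(M_i)$ of normal subgroups with trivial intersection and list the distinct subgroups $HM_i$. If $V_{a-1}=HM_i$ and $V_a=HM_{i+1}$, then $M_i$ lies in $N_{a-1}$ but not in $N_a$.

Since $V_a$ is normal in $V_{a-1}$, we can identify $X_k$ with $\F_p^k$ in such a way that the base point is $0$ and the coordinate functions satisfy
$$gx_a=x_a+\alpha_a(g),\qquad \alpha_a(g)\in C_{a-1}.$$
Here $\alpha_a$ is a cocycle, and $V_a$ is determined by $V_{a-1}$ and the class of $\alpha_a$ in $H^1(F,C_{a-1})$. The set
$$K_a=\alpha_a(N_{a-1})\cong N_{a-1}/N_a$$
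is a submodule of $C_{a-1}$. In an admissible chain it is non-zero, so it contains the constants. We choose $c_a\in N_{a-1}$ with $\alpha_a(c_a)=1$ and put $\eps_a=c_a-1$. For each admissible chain these choices are made once and for all, those at step $a$ depending only on $V_0,\dots,V_a$.

The element $c_k$ is central in $F/N_k$. The module $C_k$ is free over $\F_p[\eps_k]/(\eps_k^p)$, and multiplication by $\eps_k^{p-1}$ identifies $C_k/\eps_kC_k$ with $C_{k-1}$.

\subsection{Leading terms}

Fix an admissible chain and $0\le l\le k$. Every $f\in C_k$ is uniquely a sum of terms $\zeta_vx^v$, where $\zeta_v\in C_l$ and $v\in\Omega^k$ is supported in $\{l+1,\dots,k\}$. The non-zero term with the $\prec$-largest $v$ is the \emph{leading term over $C_l$}.

An operator $T$ on $C_k$ has \emph{order $\preceq\sigma$ over $C_l$} if $T(\zeta x^v)$ involves only monomials $x^{v'}$ with $v'\preceq v+\sigma$. Its \emph{symbol} then sends $\zeta x^v$ to the $x^{v+\sigma}$-term of $T(\zeta x^v)$, or to $0$ if there is no such monomial. The order is $\prec\sigma$ if the symbol is zero. Under composition orders add and symbols multiply. We write symbols as operators on $C_l[x_{l+1},\dots,x_k]/(x_{l+1}^p,\dots,x_k^p)$, with $\partial_a=\partial/\partial x_a$. When $C_l$ is not mentioned, $l=0$.

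\begin{lemma}\label{symbols}
\begin{enumerate}
\item[\rm(1)] Over $C_l$, an element $g\in F$ has order $\preceq0$ and symbol $\zeta x^v\mapsto(g\zeta)x^v$. In particular, for $l=0$, $g-1$ has order $\prec0$.
\item[\rm(2)] If $g\in N_{a-1}$ and $\alpha_a(g)$ has leading term $x^u$, then $g-1$ has order $\preceq u-e_a$ and symbol $x^u\partial_a$. In particular $\eps_a$ has order $\preceq-e_a$ and symbol $\partial_a$.
\item[\rm(3)] Let $Y\subseteq X_l$, $\phi\in C_l$ and $a>l$. Suppose that, at the points lying over $Y$, the element $g$ fixes $x_1,\dots,x_{a-1}$ and adds $\phi$ to $x_a$. Then over $C_l$ the operator $1_Y(g-1)$ has order $\preceq-e_a$ and symbol $1_Y\phi\,\partial_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Expand $g(\zeta x^v)=(g\zeta)\prod_b(x_b+\alpha_b(g))^{v_b}$. The reductions $x_b^p=x_b$ only lower exponents. Consider a term in which $b$ is the largest index for which a factor $\alpha_b(g)$ has been chosen. Its degree in $x_b$ is less than $v_b$, and the exponents of the later variables are unchanged. This gives (1). In (2) and (3) the terms with $b>a$ are of lower order and those with $b<a$ vanish. The terms with $b=a$ contribute $v_a\alpha_a(g)\zeta x^{v-e_a}$ and terms of lower degree in $x_a$.
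\end{proof}

Let $\cD_a\subseteq\Omega^{a-1}\subseteq\Omega^k$ be the set of exponents of the leading terms of non-zero elements of $K_a$. Applying the operators $\eps_b$ we see that $\cD_a$ is a down-set. Moreover
\begin{equation}\label{order}
\log_p[F:N_k]=|\cD_1|+\dots+|\cD_k|.
\end{equation}

\subsection{The excess of a subgroup}

Let $V\ge R$ be open in $F$ and put $C=C(V\backslash F)$. A cocycle $F\to C$ is given by its values on $g_1,\dots,g_d$, which are arbitrary. The map
$$z_V\colon Z^1(F,C)\cong C^d\to C^n,\qquad\gamma\mapsto(\gamma(r_1),\dots,\gamma(r_n)),$$
is given by the matrix of Fox derivatives of $\br$, which has entries in $\F_p[[F]]$. Its kernel is $Z^1(G,C)$, of dimension $d(V/R)+[F:V]-1$ by Shapiro's lemma. So if we define the \emph{excess} of $V$ by $\beta(V)=\dim\coker z_V/[F:V]$, then
\begin{equation}\label{excess}
d(V/R)-1=(d-n-1+\beta(V))[F:V].
\end{equation}
For open subgroups $R\le V'\le V$ we have
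\begin{equation}\label{mono}
\beta(V')\le\beta(V)\le[V:V']\,\beta(V').
\end{equation}
The first inequality is Schreier's bound. The second holds because summation over fibres is a surjection of modules $C(V'\backslash F)\to C(V\backslash F)$.

For any $H\ge R$ let $\beta(H)$ be the infimum of $\beta(V)$ over the open $V\ge H$. We call $H$ \emph{excessive} if it has infinite index and $\beta(H)>0$.

\begin{lemma}\label{koenig}
The conclusion of Theorem \ref{main} holds for $\br$ if and only if there is no excessive subgroup. If $H$ is excessive, then so is every subgroup of infinite index containing $H$, and so is every open subgroup of $H$ containing $R$.
\end{lemma}

\begin{proof}
If $\beta(V)\ge\eta>0$ for subgroups $V$ of arbitrarily large index, then (\ref{mono}) and K\"onig's lemma give an infinite chain of such subgroups, and its intersection is excessive. The converse and the assertion on larger subgroups are clear. An open subgroup of $H$ containing $R$ contains $H\cap M$ for some open normal subgroup $M\ge R$ of $F$, and $\beta(H\cap M)\ge\beta(H)/[F:M]$ by (\ref{mono}).
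\end{proof}

\subsection{Reduced subgroups}

A subgroup is \emph{weakly maximal} if it is maximal among the subgroups of infinite index in $F$. Since open subgroups are finitely generated, every subgroup of infinite index lies in a weakly maximal one. We call a weakly maximal subgroup $H$ \emph{reduced} if for every open $V\ge H$ either $[H:H_V]$ is infinite, or $H$ is normal in $V$ and $V/H\cong\Z_p$.

We use two known results. By Zelmanov's theorem \cite{Ze}, an infinite finitely generated pro-$p$ group has an element of infinite order. By the theorem of Wilson and Grigorchuk \cite[Theorem 3]{Gr}, a just infinite profinite group either is a branch group, or has an open normal subgroup which is a direct product of finitely many hereditarily just infinite groups. A branch group acts faithfully on an infinite rooted tree, transitively on each level, so that on each level the product of the rigid stabilizers $\rist(v)$ is open.

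\begin{prop}\label{reduce}
If there is an excessive subgroup, then there is a reduced one.
\end{prop}

\begin{proof}
Take a weakly maximal excessive subgroup. If it is not reduced, its core $N$ in some open subgroup $V$ is excessive by Lemma \ref{koenig}. Enlarging $N$, we may assume that $V/N$ is just infinite. Passing to an open subgroup of $V$ and enlarging $N$ again, we may assume that $V/N$ is hereditarily just infinite or branch.

Suppose first that $V/N$ is virtually $\Z_p$, and let $H\ge N$ be weakly maximal. Then $[H:N]$ is finite. If $V'\ge H$ is open and $[H:H_{V'}]$ is finite, then $V'/H_{V'}$ is virtually $\Z_p$. As $p$ is odd, its torsion elements form a finite normal subgroup with quotient $\Z_p$. By maximality this subgroup is $H/H_{V'}$. So $H$ is reduced.

In the other cases we choose $N\le P\le V$, of infinite index, with the following property: a subgroup $M$ between $N$ and $V$ which has open normalizer and contains an open subgroup of $P$ is itself open.

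If $V/N$ is hereditarily just infinite, let $P/N$ be generated by an element of infinite order; the property is then immediate. If $V/N$ is branch, let $P/N$ be the stabilizer of a ray. Given $M$, we work modulo $N$ and choose an open normal subgroup $O$ which normalizes $M$ and satisfies $O\cap P\le M$. Then $M$ contains $O\cap\rist(v)$ for every vertex $v$ off the ray. Some element of $O$ moves a vertex of the ray. Conjugating by it, we see that $M$ contains $O\cap\rist(v)$ for all $v$ on the level of that vertex. Hence $M$ is open.

Now let $H\ge P$ be weakly maximal. If $[H:H_{V'}]$ were finite for an open $V'\ge H$, then $M=(H_{V'}\cap V)N\le H$ would be open. So $H$ is reduced.
\end{proof}

\section{Sums of down-sets}\label{downsets}

Sums of subsets of $\Omega^k$ are formed in $\Z^k$ and then intersected with $\Omega^k$. This operation is associative and takes down-sets to down-sets. We write $\Lambda_j$ for the sum of $j$ copies of $\Lambda$. A \emph{box} is a down-set of the form $\prod_a\{0,\dots,b_a-1\}$.

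\begin{lemma}\label{onedim}
Let $f_1,\dots,f_{50}\colon\Omega\to[0,1]$ be non-increasing, with $f_i(0)=1$, and let $L_i=\sum_tf_i(t)$. For $\bt\in\Omega^{50}$ put $T(\bt)=\min\{p,1+\sum t_i\}$. Then
$$\sum_{t\in\Omega}\ \max_{T(\bt)>t}\ T(\bt)\prod_if_i(t_i)^{1/25}\ \ge\ \prod_iL_i^{1/25}.$$
\end{lemma}

\begin{proof}
We may assume that $L_1\ge L_2\ge\cdots$. If $L_1=1+\eta<3/2$, we use the tuples $(t,0,\dots,0)$. For $t\ge1$ we have $f_1(t)<1/2$, so the left side is at least
$$1+2\sum_{t\ge1}f_1(t)^{1/2}\ge1+2\sqrt2\,\eta\ge L_1^2,$$
which suffices. In the other cases we find a single $\bt$ such that, with $T=T(\bt)$,
\begin{equation}\label{single}
T^{50}\prod_if_i(t_i)\ge\prod_iL_i.
\end{equation}
This is enough, as the left side in the lemma is at least $T^2\prod f_i(t_i)^{1/25}$.

Suppose that $L_4>3p/4$, and put $\eta=1-L_2/p<1/4$. Take $t_1=t_2=(p-1)/2$ and the other $t_i$ zero, so that $T=p$. From $L_i\le t_i+(p-t_i)f_i(t_i)$ we get $f_i(t_i)\ge1-2\eta\ge(1-\eta)^3$ for $i=1,2$. Since $\prod L_i\le p^{50}(1-\eta)^{49}$, (\ref{single}) follows.

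Finally suppose that $L_1\ge3/2$ and $L_4\le3p/4$. Let $i\le4$ be such that $L_i\ge3/2$, and put $t_0=\lceil L_i/3\rceil\le2L_i/3$. Then $\sum_{t\ge t_0}f_i(t)\ge L_i/3$, while $\sum_{t\ge t_0}t^{-2}\le6/L_i$. So there is $t_i\ge t_0$ with $f_i(t_i)\ge L_i^2/(18t_i^2)$. Take the remaining $t_i$ to be zero.

Put $\rho=T/L_4$. If $L_4<3/2$, then $T\ge2$, and otherwise $T\ge\min\{p,4L_4/3\}$. In both cases $\rho\ge4/3$. As $t_i<T$, the quantity $Tf_i(t_i)/L_i$ is at least $1/(18\rho)$ for $i\le4$. It is at least $\rho$ for $i>4$. The product of these quantities is at least $18^{-4}(4/3)^{42}>1$, which is (\ref{single}).
\end{proof}

\begin{prop}\label{box}
If $\Lambda\subseteq\Omega^k$ is a non-empty down-set, then $\Lambda_{50}$ contains a box of size at least $|\Lambda|^2/|\Lambda_{50}|$.
\end{prop}

\begin{proof}
Let $b(\Sigma)$ be the size of the largest box in $\Sigma$. We show by induction on $k$ that for non-empty down-sets $\Lambda^1,\dots,\Lambda^{50}$ with sum $\Sigma$,
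$$b(\Sigma)\,|\Sigma|\ge\prod_i|\Lambda^i|^{1/25}.$$
The case $k=0$ is trivial. Denote by $\Sigma(t)$ and $\Lambda^i(t)$ the slices in which the last coordinate is $t$. If the slices $\Lambda^i(t_i)$ are non-empty and have sum $\Sigma'$, then $\Sigma$ contains $\Sigma'\times\{0,\dots,T(\bt)-1\}$. So for $t<T(\bt)$,
$$b(\Sigma)\,|\Sigma(t)|\ge T(\bt)\,b(\Sigma')\,|\Sigma'|\ge T(\bt)\prod_i|\Lambda^i(t_i)|^{1/25}.$$
Now sum over $t$ and apply Lemma \ref{onedim} to $f_i(t)=|\Lambda^i(t)|/|\Lambda^i(0)|$.
\end{proof}

For $E\subseteq\Omega^k$ and a non-empty down-set $\Delta$, let $\cE(E,\Delta)$ be the set of $w\in\Omega^k$ such that in every decomposition $w=u+t$ with $u,t\in\Omega^k$ we have $u\in E$ or $t\in\Delta$.

\begin{prop}\label{shadow}
$|\cE(E,\Delta)|\le(1+k|E|/|\Delta|)\,|\Delta_J|$.
\end{prop}

\begin{proof}
For one of the two sets $\Lambda=\Delta$ and $\Lambda=\Delta_{51}$, the ratio $K=|\Lambda_{51}|/|\Lambda|$ satisfies $K^2\le|\Delta_J|/|\Delta|$. In both cases $\Lambda_{101}\subseteq\Delta_J$.

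Let $B\subseteq\Lambda_{50}$ be a box given by Proposition \ref{box}, with sides $b_a$. Let $\Theta$ be the set of $t\in\Omega^k$ such that $b_a$ divides $t_a$ and $t_a+b_a\le p$ for all $a$. The boxes $t+B$ with $t\in\Theta\cap\Lambda$ are disjoint subsets of $\Lambda_{51}$ of size $|B|$. Hence $|\Theta\cap\Lambda|\le K^2$.

Let $w\in\cE(E,\Delta)$, and let $t$ be the largest element of $\Theta$ with $t\le w$. Then $w-t\in B+B$. So if $t\in\Lambda$, then $w\in\Lambda_{101}$. Otherwise there is a minimal element $t'$ of $\Theta\setminus\Lambda$ with $t'\le w$, and $w-t'\in E$. Such a $t'$ lies in $(\Theta\cap\Lambda)+b_ae_a$ for some $a$, so there are at most $kK^2$ possibilities for it.
\end{proof}

\section{Finite chains}\label{finite}

For an admissible chain of length $k$ we put $\Delta=\cD_1\cup\dots\cup\cD_k$ and call $D=|\Delta_J|$ its \emph{complexity}.

\subsection{The number of chains}

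\begin{prop}\label{count}
If $k$ is large enough in terms of $d$, then for every $D$ there are at most $p^{k^9D}$ admissible chains of length $k$ and complexity $D$.
\end{prop}

\begin{proof}
There are at most $p^{kD}$ possibilities for $\Delta$. Fix $\Delta$ and an admissible chain of length $a<k$ with $\cD_1,\dots,\cD_a\subseteq\Delta$. An \emph{extension} is a subgroup $V_{a+1}$ such that the longer chain is admissible and $\cD_{a+1}\subseteq\Delta$. It suffices to show that there are $p^{O(k^7)D}$ extensions.

Consider the list of at most $d+k^2$ elements $q$ consisting of the $g_i$ and the $[c_b,c_{b'}]$ with $b<b'\le a$. Put $\rho(q)=0$ in the first case and $\rho(q)=-e_b-e_{b'}$ in the second. With $\ad(c)(g)=[c,g]$, define
$$q_u=\ad(c_1)^{u_1}\cdots\ad(c_a)^{u_a}(q),\qquad u\in\Omega^a,$$
and let $P(q,u)$ be the subgroup generated by the $q_{u'}$ with $u'\succ u$.

The \emph{profile} of an extension is the set $E$ of those $u$ for which $q_u\notin P(q,u)N_{a+1}$ for some $q$ in the list. For fixed $q$ the subgroups $P(q,u)N_{a+1}$ are linearly ordered. So (\ref{order}) gives $|E|\le(d+k^2)k|\Delta|$, and there are $p^{O(k^4)D}$ profiles.

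Define the \emph{level} of a non-zero cocycle $\gamma\colon F\to C_a$ to be the $\prec$-least $\sigma\in\Z^a$ such that all monomials of each $\gamma(g_i)$ have exponent $\preceq\sigma$, and all monomials of each $\gamma(c_b)$ have exponent $\preceq\sigma-e_b$. The level of a non-zero cohomology class is the least level of a representative. This gives a filtration of $H^1(F,C_a)$ whose successive quotients have dimension at most $d+k$.

\medskip
{\it Claim 1.} Let $\gamma$ be a representative of least level $\sigma$ of a non-zero class. Then either $\sigma=pe_b$ for some $b$, or there is $q$ in the list with the following property. The vector $w=\sigma+\rho(q)$ lies in $\Omega^a$, and for all $u\in\Omega^a$ with $u\le w$ and all $g\in P(q,u)$, the leading term of $\gamma(q_ug)$ has exponent $w-u$.
\medskip

Since the $g_i$ generate $F$, all values of $\gamma$ involve only exponents $\preceq\sigma$. For $\rho\in\Z^a$ let $\cG_\rho$ be the set of $g\in F$ such that $g-1$ has order $\prec\rho$ and $\gamma(g)$ involves only exponents $\preceq\sigma+\rho$. For $g\in\cG_\rho$ let $\chi_\rho(g)$ be the coefficient of $x^{\sigma+\rho}$ in $\gamma(g)$; it is zero if $\sigma+\rho\notin\Omega^a$. By Lemma \ref{symbols}(1), $\cG_\rho$ is a subgroup, $\chi_\rho$ is a homomorphism, and $\cG_0=F$. If $\rho'\prec\rho$, then $\cG_{\rho'}\le\ker\chi_\rho$.

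The identity $[c,g]-1=((c-1)(g-1)-(g-1)(c-1))c^{-1}g^{-1}$, together with (\ref{comm}), shows that for $g\in\cG_\rho$,
\begin{equation}\label{step}
[c_b,g]\in\cG_{\rho-e_b},\qquad\chi_{\rho-e_b}([c_b,g])=(\sigma+\rho)_b\,\chi_\rho(g).
\end{equation}
Indeed the second and third terms of (\ref{comm}) involve only exponents $\prec\sigma+\rho-e_b$. Let $\mu_b$ be the coefficient of $x^{\sigma-e_b}$ in $\gamma(c_b)$. Since $\partial_b$ and $\partial_{b'}$ commute, the same two identities give
$$[c_b,c_{b'}]\in\cG_{-e_b-e_{b'}},\qquad\chi_{-e_b-e_{b'}}([c_b,c_{b'}])=\sigma_b\mu_{b'}-\sigma_{b'}\mu_b.$$

Suppose that $\chi_{\rho(q)}(q)\ne0$ for some $q$ in the list. Then $w\in\Omega^a$. By (\ref{step}) we have $q_u\in\cG_{\rho(q)-u}$ for all $u$, and $\chi_{\rho(q)-u}(q_u)\ne0$ for $u\le w$. Also $P(q,u)\le\ker\chi_{\rho(q)-u}$. So $q$ has the required property.

Suppose that there is no such $q$. Then $\chi_0(g_i)=0$ for all $i$, so some $\mu_b$ is non-zero and $\sigma-e_b\in\Omega^a$. Moreover $\sigma_b\mu_{b'}=\sigma_{b'}\mu_b$ in $\F_p$ for all $b'$. If $\sigma_b=p$, this forces $\sigma=pe_b$. If $\sigma_b<p$, put $\lambda=\mu_b/\sigma_b$. Then $\mu_{b'}=\lambda\sigma_{b'}$ for all $b'$, and subtracting the coboundary of $\lambda x^\sigma$ lowers the level of $\gamma$. This contradiction proves Claim 1.

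\medskip
{\it Claim 2.} Let $\alpha',\alpha''$ be the cocycles of two different extensions with profile $E$. Apply Claim 1 to the class of $\alpha''-\alpha'$. If the second alternative holds, then $w\in\cE(E,\Delta)$.
\medskip

Let $u\le w$ with $u\notin E$. Then $q_ug$ lies in the core $N'$ of the first extension for some $g\in P(q,u)$. We have $N'\le N_a$ and $\alpha'(N')=0$. Hence $\gamma(q_ug)=\alpha''(q_ug)$ belongs to the module $K_{a+1}$ of the second extension. By Claim 1, $w-u\in\Delta$. This proves Claim 2.

\medskip
By Proposition \ref{shadow} we have $|\cE(E,\Delta)|=O(k^4)D$. So the levels of the differences of extensions with profile $E$ lie in a fixed set of size $O(k^6)D$. Choose a basis of $H^1(F,C_a)$ adapted to the filtration. An extension with profile $E$ is then determined by the coordinates of its class at those levels, and there are $O(k^7)D$ such coordinates.
\end{proof}

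\subsection{Operators of large rank}

\begin{lemma}\label{code}
Let $\mathcal C$ be a translation-invariant space of functions $\F_p^k\to\F_p$, and let $A\subseteq\F_p^k$ with $|A|\ge\theta p^k$. Then $\mathcal C$ has a subspace of dimension at least $\frac\theta2\dim\mathcal C$ whose non-zero elements are non-zero at more than $|A|/4$ points of $A$.
\end{lemma}

\begin{proof}
Let $\mathcal L$ be the set of elements of $\mathcal C$ that are non-zero at no more than $|A|/4$ points of $A$, and let $f$ be uniformly distributed in $\mathcal L$. Write $\mathbf H$ for entropy to the base $p$. Since $\mathbf H(f(x))\le\log_p2+\Pr(f(x)\ne0)$, the average of $\mathbf H(f(x))$ over $A$ is at most $1/2$. So its average over $\F_p^k$ is at most $1-\theta/2$.

There is a set $I$ of $\dim\mathcal C$ points such that restriction to $I$ is injective on $\mathcal C$, and every translate of $I$ has the same property. Averaging the inequality $\mathbf H(f)\le\sum_{x\in I+t}\mathbf H(f(x))$ over $t$ gives $\log_p|\mathcal L|\le(1-\theta/2)\dim\mathcal C$. A subspace $\mathcal C'$ which is maximal subject to $\mathcal C'\cap\mathcal L=0$ satisfies $\mathcal C'+\mathcal L=\mathcal C$, so it is large enough.
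\end{proof}

From now on $\theta=p^{-(2J+11)}$ and $\delta=\theta/8$.

\begin{prop}\label{rank}
For each $l$ there is $\kappa_l>0$ such that the following holds for all large $k$ and every admissible chain of length $k$ and complexity $D$. There is a subspace $\cY\le\F_p[N_l/N_k]$ of dimension at least $\kappa_lk^{10}D$ such that, for every non-zero $y\in\cY$, the operator $\eps_k^{h+1}y$ on $C_k$ has rank greater than $2\delta p^k$.
\end{prop}

\begin{proof}
At least $D/p^l$ elements of the down-set $\Delta_J$ vanish in the first $l$ coordinates. Each of them lies in $\cD_{a_1}+\dots+\cD_{a_J}$ for some $k\ge a_1\ge\dots\ge a_J>l$, because a summand from $\cD_a$ with $a\le l$ must be zero. So we can fix $a_1,\dots,a_J$ such that the down-set $\cD$ of elements of this sum vanishing in the first $l$ coordinates has size at least $D/(p^lk^J)$.

For $u\in\cD$ write $u=u^1+\dots+u^J$ with $u^i\in\cD_{a_i}$. Choose $q_i\in N_{a_i-1}$ such that $\alpha_{a_i}(q_i)$ has leading term $x^{u^i}$. For a subset $S\subseteq\{l+1,\dots,k-1\}$ of size $J+10$ put
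$$y_{u,S}=(q_1-1)\cdots(q_J-1)\prod_b\eps_b^{u_b}\prod_{b\in S}\eps_b\in\F_p[N_l/N_k],$$
$$\tau_S=(h+1)e_k+e_{a_1}+\dots+e_{a_J}+\sum_{b\in S}e_b.$$
The monomial $x^{u^i}$ involves only variables of index less than $a_i$, so it commutes with $\partial_k$ and with $\partial_{a_1},\dots,\partial_{a_i}$. Hence, by Lemma \ref{symbols}(2), the operator $\eps_k^{h+1}y_{u,S}$ has order $\preceq-\tau_S$ and symbol $x^u\partial^u\partial^{\tau_S}$.

All coordinates of $\tau_S$ are at most $h+1+J\le p-1$, and at most $2J+11$ of them are non-zero. So the set $A_S=\{v\in\Omega^k: v+\tau_S\in\Omega^k\}$ has at least $\theta p^k$ elements. For $v\in A_S$ the symbol sends $x^{v+\tau_S}$ to
$$\lambda_v\,\phi_u(v)\,x^v,\qquad\phi_u(v)=\prod_bv_b(v_b-1)\cdots(v_b-u_b+1),$$
where $\lambda_v\ne0$ does not depend on $u$.

Since $\cD$ is a down-set, the functions $\phi_u$ with $u\in\cD$ form a basis of a translation-invariant space of functions on $\F_p^k$. Lemma \ref{code} therefore gives a space $\cY_S$ of linear combinations of the $y_{u,S}$, of dimension at least $\theta|\cD|/2$, such that for each non-zero $y\in\cY_S$ the symbol of $\eps_k^{h+1}y$ has rank greater than $\theta p^k/4$.

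Consider a sum of elements of the various $\cY_S$, not all zero. The vectors $\tau_S$ are distinct, so after multiplication by $\eps_k^{h+1}$ the sum has the same symbol as one of its non-zero terms. The rank of an operator is at least the rank of its symbol. Hence the sum $\cY$ of the spaces $\cY_S$ is direct and has the required property, and
$$\dim\cY\ge\binom{k-l-1}{J+10}\frac{\theta D}{2p^lk^J}.\qedhere$$
\end{proof}

\subsection{Exceptional presentations}

Fix an admissible chain of length $k$ and write $\eps=\eps_k$. For $\br\in N_k^n$ we have the map $z=z_{V_k}\colon C_k^d\to C_k^n$. It commutes with $\eps$. The assignment $\br\mapsto z$ is a continuous homomorphism from $N_k^n$ onto a finite vector space $\cZ$. So if $\br$ is uniformly distributed in $N_k^n$, then $z$ is uniformly distributed in $\cZ$. For $q\in N_k$ and a column $w\in\F_p[F]^n$, the map $\gamma\mapsto w\gamma(q)$ belongs to $\cZ$. In particular $\cP=\eps^h\cZ$ is a subspace of $\cZ$.

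For $z,\pi\in\cZ$ put
$$\ell(z)=\rk z-p\rk(z\bmod\eps),\qquad\|\pi\|_z=\dim\big((\pi(\ker z)+\im z)/\im z\big).$$
The function $\|\cdot\|_z$ is even and subadditive.

\begin{lemma}\label{schur}
If $z\in\cZ$ and $\pi\in\cP$, then $\|\pi\|_z\le\ell(z)+\ell(z+\pi)$.
\end{lemma}

\begin{proof}
Choose bases over $\F_p[\eps]/(\eps^p)$ in which $z=\left(\begin{smallmatrix}1&0\\0&A\end{smallmatrix}\right)$ with $A\equiv0\bmod\eps$. Then $\ell(z)=\rk A$. Write $\pi=(\pi_{ij})$ in the same block form. Since $2h\ge p$, we have $\pi_{21}(1+\pi_{11})^{-1}\pi_{12}=0$. So $\ell(z+\pi)=\rk(A+\pi_{22})$, and $\|\pi\|_z\le\rk\pi_{22}\le\ell(z)+\ell(z+\pi)$.
\end{proof}

Let $l<k$ and $s\ge1$. We call $z\in\cZ$ \emph{$(l,s)$-exceptional} if
\begin{itemize}
\item[(E1)] $\ell(z)\le\delta p^k/(4s)$, and
\item[(E2)] there are linear maps $\Psi_1,\dots,\Psi_s\colon\F_p[N_l/N_k]\to\cP$ such that for all $y$,
$$\rk(\eps^{h+1}y)\le\delta p^k+\sum_{i=1}^s\|\Psi_i(y)\|_z.$$
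\end{itemize}

\begin{prop}\label{rare}
Fix $l$ and $s$. For all large $k$ and every admissible chain of length $k$ and complexity $D$, the proportion of $(l,s)$-exceptional elements in $\cZ$ is at most $p^{-\kappa_lk^{10}D/s}$.
\end{prop}

\begin{proof}
We bound the proportion in each coset of $\cP$. Let $z$ be an exceptional element of the coset, with maps $\Psi_i$. By (E1) and Lemma \ref{schur}, all exceptional elements of the coset lie in $z+\mathcal B$, where
$$\mathcal B=\{\pi\in\cP:\|\pi\|_z\le\delta p^k/(2s)\}.$$
Let $\mu=|\mathcal B|/|\cP|$, and let $\cY$ be the space given by Proposition \ref{rank}. Choose $\pi_1,\dots,\pi_s\in\cP$ independently and uniformly at random. The expected number of $y\in\cY$ with $\Psi_i(y)+\pi_i\in\mathcal B$ for all $i$ is $\mu^s|\cY|$. If $y$ and $y'$ are two such elements, then (E2) gives $\rk(\eps^{h+1}(y-y'))\le2\delta p^k$, so $y=y'$. Hence $\mu^s|\cY|\le1$.
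\end{proof}

\section{Excessive subgroups}\label{excessive}

In the first two subsections $\br$ is fixed, $H$ is a reduced excessive subgroup, and $(V_k)$ is an admissible chain with intersection $H$. We write $z_k=z_{V_k}$ and $\beta_k=\beta(V_k)$. Every open subgroup containing $H$ contains some $V_k$, so $\beta_k$ decreases to $\beta=\beta(H)>0$.

\subsection{The cokernel of the Fox matrix}

For an open subgroup $V\ge H$ let $\cR(V)$ be the algebra of operators on $C(H\backslash F)$ generated by $F$ and by the multiplications by elements of $C(V\backslash F)$. It preserves $C_k$ whenever $V_k\le V$. For a finite set $W$ of columns in $\cR(V)^n$ put
$$\cW_k(W)=\{f\in C_k: wf\in\im z_k\text{ for all }w\in W\},$$
$$\omega_k(W)=p^{-k}\dim\cW_k(W),\qquad\omega(W)=\limsup_k\omega_k(W).$$
Let $\omega(V)$ be the infimum of $\omega(W)$ over all such $W$. If $V'\le V$, then $\omega(V')\le\omega(V)$.

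\begin{prop}\label{nondeg}
We have $\omega(F)=0$. That is, there are finite sets $W\subset\F_p[F]^n$ with $\omega(W)$ arbitrarily small.
\end{prop}

\begin{proof}
Let $l\le k$. For a subspace $\mathcal U$ of $C_k$ or $C_k^n$, let $\mathcal U[v]$ be the space formed by $0$ and the coefficients of those leading terms over $C_l$ of elements of $\mathcal U$ that have exponent $v$. Then $\dim\mathcal U=\sum_v\dim\mathcal U[v]$. By Lemma \ref{symbols}(1), $(\im z_k)[v]$ contains $\im z_l$. If $e(v)$ denotes the codimension, then
\begin{equation}\label{esum}
\sum_ve(v)=(\beta_l-\beta_k)p^k\le(\beta_l-\beta)p^k.
\end{equation}

We shall use the following observation. Let $W$ and $W'$ be finite sets of columns and fix $v$. Suppose that for each $w\in W$ some element of $W'$ has order $\preceq\sigma_w$ over $C_l$ and a symbol which sends $\zeta x^v$ to $\lambda_w(w\zeta)x^{v+\sigma_w}$, with $\lambda_w\in\F_p^\times$. Then $w\zeta\in(\im z_k)[v+\sigma_w]$ for every $\zeta\in\cW_k(W')[v]$. Therefore
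\begin{equation}\label{slice}
\dim\cW_k(W')[v]\le\dim\cW_l(W)+\sum_{w\in W}e(v+\sigma_w).
\end{equation}

\medskip
{\it Claim 1.} $\omega(V_l)\to0$ as $l\to\infty$.
\medskip

The algebra $\cR(V_l)$ acts on $C_l$ as the full endomorphism algebra, and $\dim\coker z_l\ge\beta\dim C_l$. So there is a set $W\subset\cR(V_l)^n$ of at most $\lceil1/\beta\rceil$ columns with $\cW_l(W)=0$. Apply (\ref{slice}) with $W'=W$ and $\sigma_w=0$, and sum over $v$. By (\ref{esum}) we get $\omega(W)\le\lceil1/\beta\rceil(\beta_l-\beta)$.

\medskip
{\it Claim 2.} If $V\ge H$ is open and $[H:H_V]$ is infinite, then there is a subgroup $V'\ge H$ of index $p$ in $V$ with $\omega(V')=\omega(V)$.
\medskip

Let $Y=H\backslash V$, and let $Y_a$ be its image in $X_a$. When $V_{a-1}\le V$, let $L_a$ be the set of restrictions to $Y_{a-1}$ of the functions $\alpha_a(g)$, where $g\in V$ acts trivially on $Y_{a-1}$. This is a $V$-submodule of $C(Y_{a-1})$.

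Suppose that $L_a$ consists of constants for all $a>l$. An element $g\in H$ fixes the base point, so $\alpha_a(g)$ vanishes there. By induction on $a$, if $g$ acts trivially on $Y_l$, then it acts trivially on $Y$. This makes $[H:H_V]$ finite, contrary to the hypothesis.

So infinitely many $L_a$ contain a non-constant function. Since $V$ is a pro-$p$ group, each of these contains a non-constant $\phi$ such that $g\phi=\phi+\chi(g)$ for a homomorphism $\chi\colon V\to\F_p$. There are only finitely many such functions on $Y$. So we can fix one $\phi$ which lies in $L_a$ for infinitely many $a$. For these $a$ let $q_a\in V$ be an element giving rise to $\phi$. We extend $\phi$ by zero and put $V'=\ker\chi$. Then $H\le V'$, and $\cR(V')$ is spanned by the operators $g\,1_Y\phi^jg'$ with $g,g'\in F$ and $0\le j<p$.

Let $W\subset\cR(V')^n$ be finite. We have to show that $\omega(V)\le\omega(W)$. Replacing $W$ by a set whose span contains it, we may assume that each $w\in W$ has a single non-zero entry, of the above form. Take $l$ with $V_l\le V'$, and a set $I$ of $m$ indices $a>l$ with $\phi\in L_a$. Let $W'\subset\cR(V)^n$ be obtained from $W$ by replacing $1_Y\phi^j$ with $1_Y(q_a-1)^j$, for all $a\in I$.

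By Lemma \ref{symbols}(3), the operator $1_Y(q_a-1)^j$ has order $\preceq-je_a$ and symbol $1_Y\phi^j\partial_a^j$. So (\ref{slice}) applies to every $v$ such that $v_a=p-1$ for some $a\in I$. The remaining $v$ form a proportion $(1-1/p)^m$. Summing over $v$ and using (\ref{esum}), we obtain
$$\omega(V)\le\omega(W')\le\omega_l(W)+(1-1/p)^m+m|W|(\beta_l-\beta).$$
Now let $l\to\infty$ and then $m\to\infty$.

\medskip
{\it Claim 3.} If $H$ is normal in the open subgroup $V$ and $V/H\cong\Z_p$, then $\omega(V)=0$.
\medskip

Let $Y$ and $Y_k$ be as before, and let $t_1,\dots,t_m$ be a left transversal for $V$ in $F$. For large $k$ we have $C_k=\bigoplus t_iC(Y_k)$, and $C(Y_k)$ is a cyclic module over $\F_p[[V/H]]\cong\F_p[[T]]$. In this decomposition $z_k$ is given by an $nm\times dm$ matrix $Z$ over $\F_p[[T]]$ which does not depend on $k$. Since $\dim\coker z_k$ is unbounded, $\xi Z=0$ for some non-zero row $\xi$.

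Let $\xi_{ji}\ne0$ be an entry of $\xi$, corresponding to the $j$-th relator and to $t_i$. Let $W$ consist of the columns whose only non-zero entry is $t_i1_Yt_{i'}^{-1}$ in position $j$, for $1\le i'\le m$. Every component of an element of $\cW_k(W)$ is annihilated by $\xi_{ji}$. So $\dim\cW_k(W)$ is bounded, and $\omega(W)=0$.

\medskip
To finish the proof, start with $V=F$ and apply Claim 2 as long as possible. If the process stops, then Claim 3 applies, because $H$ is reduced. Otherwise we obtain an infinite chain of subgroups $V\ge H$ with $\omega(V)=\omega(F)$. Its intersection is $H$, because $H$ is weakly maximal. So every $V_l$ contains a member of this chain, and $\omega(F)\le\omega(V_l)$. Claim 1 gives $\omega(F)=0$.
\end{proof}

\subsection{The kernel of the Fox matrix}

\begin{prop}\label{exceptional}
There are $l$ and $s$ such that $z_k$ is $(l,s)$-exceptional for all large $k$.
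\end{prop}

\begin{proof}
We have $\ell(z_k)=(\beta_{k-1}-\beta_k)p^k=o(p^k)$. So (E1) holds for large $k$, whatever $s$ is.

Put $d_k=d(V_k/R)$ and $\lambda=d-n-1+\beta>0$. By (\ref{excess}) we have $d_k\ge\lambda p^k$ and $d_k/p^k\to\lambda$. Choose $l$ such that
$$\lambda p^l-1\ge(1-\delta/2)\,d_l,$$
and choose $q_1,\dots,q_{d_l}\in V_l$ generating $V_l/R$. By Proposition \ref{nondeg} there is a finite set $W\subset\F_p[F]^n$ with $\omega(W)<\delta/(2p^l)$. Put $s=p^l|W|$.

Let $k$ be large, and write $c=c_k$, $\eps=\eps_k$ and $Y=V_k\backslash V_l\subseteq X_k$. Consider the map
$$\ker z_k=Z^1(G,C_k)\to C(Y)^{d_l},\qquad\gamma\mapsto(\gamma(q_i)|_Y)_i.$$
By Shapiro's lemma its kernel consists of coboundaries, so its image has dimension at least $d_k$. The cocycles with $\gamma(c)|_Y=0$ form a subspace $Z_0$ of codimension at most $|Y|$, and the image of $Z_0$ has dimension at least $d_k-|Y|\ge(\lambda p^l-1)|Y|$. Hence for some $q=q_i$ the space
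$$\mathcal U=\{\gamma(q)|_Y:\gamma\in Z_0\}$$
has codimension at most $\delta|Y|/2$ in $C(Y)$.

Since $c$ is central in $F/N_k$, we have $[c,q]\in N_k$, and (\ref{comm}) gives $\gamma([c,q])=\eps\gamma(q)-(q-1)\gamma(c)$. For $\gamma\in Z_0$ the last term vanishes on $Y$. So the space $\cS=\{\gamma([c,q]):\gamma\in\ker z_k\}$ satisfies $1_Y\cS\supseteq\eps\,\mathcal U$.

Write $C_k=\bigoplus_t tC(Y)$, where $t$ runs over a left transversal for $V_l$ in $F$. Both $\eps$ and any $y\in\F_p[N_l/N_k]$ preserve the summands. So the projection of $\eps^hyt\,\cS$ to $tC(Y)$ contains $\eps^{h+1}yt\,\mathcal U$. It follows that
\begin{equation}\label{rk1}
\rk(\eps^{h+1}y)\le\frac{\delta p^k}2+\sum_t\dim(\eps^hyt\,\cS).
\end{equation}
For $w\in W$ define $\Psi_{w,t}(y)\in\cP$ to be the map $\gamma\mapsto w\,\eps^hyt\,\gamma([c,q])$. The natural map
$$\eps^hyt\,\cS\to\bigoplus_{w\in W}(w\,\eps^hyt\,\cS+\im z_k)/\im z_k$$
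has its kernel in $\cW_k(W)$. For large $k$ this gives
$$\dim(\eps^hyt\,\cS)\le\frac{\delta p^k}{2p^l}+\sum_{w\in W}\|\Psi_{w,t}(y)\|_{z_k}.$$
Substituting this in (\ref{rk1}), we obtain (E2).
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal A_k(l,s)$ be the set of $\br\in F^n$ for which there is an admissible chain of length $k$ such that $\br\in N_k^n$ and $z_{V_k}$ is $(l,s)$-exceptional. By Propositions \ref{count} and \ref{rare}, for fixed $l,s$ and large $k$ the measure of this set is at most
$$\sum_{D\ge1}p^{(k^9-\kappa_lk^{10}/s)D},$$
which tends to $0$ as $k\to\infty$. So the set of $\br$ lying in $\mathcal A_k(l,s)$ for all large $k$ has measure zero, and so has the union of these sets over all $l$ and $s$.

If the conclusion of the theorem fails for $\br$, then Lemma \ref{koenig} and Proposition \ref{reduce} provide a reduced excessive subgroup. By Proposition \ref{exceptional}, $\br$ belongs to this union.
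\end{proof}

\section{Applications}

\subsection{Subgroup growth and normal subgroups}

\begin{proof}[Proof of Theorem \ref{counter}]
The set $\Phi(F)^{d-1}$ has positive measure, so Theorem \ref{main} applies to almost all of its elements. For these we have $d(G)=d$ and $d(U)=o([G:U])$. A subgroup of index $p^k$ is reached by $k$ steps of index $p$, so
$$\log_pa_{p^k}(G)\le\sum_{i<k}\max_{[G:U]=p^i}d(U)=o(p^k).$$
The presentation gives $\dim H^2(G,\F_p)\le d-1$. If the inequality were strict, $G$ would have a presentation with $d$ generators and $d-2$ relators, and (\ref{lower}) would give $d(U)>[G:U]$. Hence $\ochi_2(G,\F_p)=0$. As $d\ge3$, the group $G$ is neither $\Z_p$ nor $\Z_p\rtimes\Z_p$.
\end{proof}

The next argument is a variant of the one used in \cite[\S3.2]{GJPZ} for groups with vanishing rank gradient.

\begin{proof}[Proof of Corollary \ref{normal}]
Suppose that $\br$ has no excessive subgroup. Let $N\ge R$ be normal of infinite index in $F$, and let $(V_k)$ be a chain of normal subgroups with intersection $N$. By Shapiro's lemma $H^2(N/R,\F_p)\cong H^2(G,C(N\backslash F))$, and this embeds in the direct limit of the spaces $\coker z_{V_k}$.

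Suppose that the limit is non-zero. Then some $\xi\in C_l^n$ has non-zero image in $\coker z_{V_k}$ for all $k\ge l$. The group $V_l/V_k$ acts freely on $X_k$ by left multiplication, and this action commutes with $z_{V_k}$. The vector $\xi$ is invariant, so it is the norm of some $\xi'\in C_k^n$. The norm element spans the unique minimal left ideal of $\F_p[V_l/V_k]$. Hence the image of $\xi'$ generates a free submodule of $\coker z_{V_k}$, and $\beta(V_k)\ge p^{-l}$ for all $k$. This makes $N$ excessive, a contradiction. So $H^2(N/R,\F_p)=0$ and $N/R$ is free pro-$p$.
\end{proof}

\subsection{Discrete groups}\label{discrete}

Donoso-Echenique and Silva \cite{DS} have shown that in the few-relator model a random group with $d$ generators and $n<d$ relators has first $L^2$-Betti number and absolute rank gradient equal to $d-n-1$. The absolute rank gradient is an infimum over normal subgroups of finite index. Theorem \ref{main} controls the mod $p$ homology of all large $p$-covers.

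\begin{corollary}
Let $p>11000$ and $1\le n<d$. Let $\Gamma_L$ be the discrete group with generators $g_1,\dots,g_d$ and $n$ independent random relators, each a product of $L$ independent uniformly distributed letters $g_i^{\pm1}$. For every $\eta>0$ there is $m$ such that, for all large $L$, with probability at least $1-\eta$ every subnormal subgroup $\Lambda\le\Gamma_L$ of $p$-power index at least $m$ satisfies
$$0<\frac{\dim H^1(\Lambda,\F_p)}{[\Gamma_L:\Lambda]}-(d-n-1)<\eta.$$
\end{corollary}

\begin{proof}
By Theorem \ref{main} we can choose $m=p^k>2/\eta$ such that, with Haar probability greater than $1-\eta/2$, all subgroups $V\ge R$ of index $m$ have $\beta(V)<\eta/2$. By (\ref{mono}) the same then holds for all subgroups of larger index. This event depends only on the image of $\br$ in a finite quotient of $F$. That quotient has odd order, so the simple random walk on it converges to the uniform distribution.

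Subnormal subgroups of $p$-power index in $\Gamma_L$ correspond to open subgroups of its pro-$p$ completion $G_\br$, and the correspondence preserves the index and $H^1(-,\F_p)$. Now apply (\ref{excess}).
\end{proof}

We needed $p$ to be large in order to multiply $J$ elements of the same module $K_a$ in Proposition \ref{rank}, which is possible only while $\partial_a^J\ne0$. We end with the two questions that the proof leaves open.

\begin{question}
Does Theorem \ref{main} hold for every prime $p$?
\end{question}

\begin{question}
Let $G$ be a random pro-$p$ group of deficiency one with $d(G)\ge3$. Is the maximum of $d(U)$ over the subgroups of index at most $m$ bounded by $m/(\log m)^{1/2+o(1)}$, the order of magnitude found in \cite{La1} for $p=2$?
\end{question}

\begin{thebibliography}{99}

\bibitem{AWZ} K. Ardakov, F. Wei, J. J. Zhang, Reflexive ideals in Iwasawa algebras, Adv. Math. 218 (2008), 865--901.

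\bibitem{BS} Y. Barnea, J.-C. Schlage-Puchta, Large normal subgroup growth and large characteristic subgroup growth, arXiv:1703.07866.

\bibitem{BM} L. Bazzi, S. Mitter, Some randomized code constructions from group actions, IEEE Trans. Inform. Theory 52 (2006), 3210--3219.

\bibitem{BE} N. Boston, J. Ellenberg, Random pro-$p$ groups, braid groups, and random tame Galois groups, Groups Geom. Dyn. 5 (2011), 265--280.

\bibitem{DS} M. Donoso-Echenique, E. Silva, The first $\ell^2$-Betti number, cost and rank gradient of few-relator random groups, arXiv:2610.29502.

\bibitem{FR} G.-L. Feng, T. R. N. Rao, Decoding algebraic-geometric codes up to the designed minimum distance, IEEE Trans. Inform. Theory 39 (1993), 37--45.

\bibitem{GT} B. Green, T. Tao, Freiman's theorem in finite fields via extremal set theory, Combin. Probab. Comput. 18 (2009), 335--355.

\bibitem{Gr} R. I. Grigorchuk, Just infinite branch groups, in: New horizons in pro-$p$ groups, Progr. Math. 184, Birkh\"auser, 2000, 121--179.

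\bibitem{GJPZ} F. Grunewald, A. Jaikin-Zapirain, A. G. S. Pinto, P. A. Zalesskii, Normal subgroups of profinite groups of non-negative deficiency, J. Pure Appl. Algebra 218 (2014), 804--828; arXiv:0810.2027.

\bibitem{JS} A. Jaikin-Zapirain, H. Souza, Sylvester domains and pro-$p$ groups, arXiv:2402.14130.

\bibitem{Ka} L. Kaloujnine, La structure des $p$-groupes de Sylow des groupes sym\'etriques finis, Ann. Sci. \'Ecole Norm. Sup. 65 (1948), 239--276.

\bibitem{La1} M. Lackenby, New lower bounds on subgroup growth and homology growth, Proc. London Math. Soc. 98 (2009), 271--297.

\bibitem{La2} M. Lackenby, Large groups, property $(\tau)$ and the homology growth of subgroups, Math. Proc. Cambridge Philos. Soc. 146 (2009), 625--648.

\bibitem{LW} Y. Liu, M. M. Wood, The free group on $n$ generators modulo $n+u$ random relations as $n$ goes to infinity, J. Reine Angew. Math. 762 (2020), 123--166.

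\bibitem{Ze} E. Zelmanov, On periodic compact groups, Israel J. Math. 77 (1992), 83--95.

\end{thebibliography}

\end{document}
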